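# Commutative fusion hypergroups and $q$-deformations of compact groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the structure of finitely generated unitary tensor categories whose fusion hypergroup is commutative. No braiding, amenability or prescribed fusion ring is assumed. Every such category has a locally finite extension built from a fusion category and a Drinfeld–Jimbo deformation $G_q$ of a compact connected Lie group. In particular, the representation category of a compact matrix quantum group with commutative fusion rules and torsion-free dual is a $3$-cocycle twist of $\operatorname{Rep}G_q$. This identifies Voit's deformation of its hypergroup, which Alaghmandan and Crann asked about. An example shows that the extension can have infinite index.

## 1. Introduction

The irreducible representations of a compact group form a discrete commutative hypergroup, which governs the harmonic analysis of class functions. The hypergroup of a compact quantum group is also commutative in many of the most studied cases. These include the deformations $G_q$, their twists, and quantum groups monoidally equivalent to them, such as $O_N^+$ and $S_N^+$.

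Alaghmandan and Crann [AC] close their study of Fourier algebras of hypergroups with two questions on compact quantum groups with commutative fusion rules. One asks for Voit's deformation [Vo] of the hypergroup. The other asks whether weak amenability of the hypergroup passes to the quantum group. Both depend on a more basic problem: what are these quantum groups?

Earlier classification theorems start from more structure. Doplicher and Roberts [DR] assume a symmetry. Kazhdan and Wenzl [KW], Tuba and Wenzl [TW], and Neshveyev and Yamashita [NY3] prescribe the fusion rules of a classical group. Finiteness properties of commutative representation rings were studied in [CDPR].

We assume only that $X\otimes Y\cong Y\otimes X$ for all $X,Y$, with no coherence between these isomorphisms. Our main result, Theorem 2.4, extracts from this a maximal torus, a root system and deformation parameters. It shows that the resulting $q$-deformation accounts for the whole category, up to an increasing union of Q-systems. In the torsion-free case this gives a classification up to monoidal equivalence (Theorem 6.1). That case answers the first question above and reduces the second to the higher rank $G_q$, which we do not treat.

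Several ideas are borrowed:

- The construction of the torus uses entropy increments as in [KV], and is modelled on categorical Poisson boundaries [NY1].
- Proposition 4.4 adapts the treatment of harmonic cocycles in [Oz, EO].
- Recognizing quantum groups by the growth of Nichols algebras goes back to Rosso [Ro]; see also [AS].
- Section 5 uses highest weight intertwiners as in [EV].

Section 2 fixes notation and states the main result. Section 3 constructs the torus and Section 4 the roots. Section 5 completes the proof, and Section 6 contains the applications.

## 2. Preliminaries and notations

### 2.1. Extensions and gradings

We follow [NT]. A *unitary tensor category* is a strict rigid C\*-tensor category with simple unit. We write $XY$ for $X\otimes Y$.

Throughout, $\mathcal C$ is such a category, with set of simple objects $I$ and dimension $d$. It has commutative fusion rules and is generated by a self-dual object $V\supset\mathbb 1$. The matrix $\Gamma(Y,Z)=[YV:Z]$ makes $I$ a connected graph of bounded degree. Let $\delta$ be its norm on $\ell^2(I)$. If $\psi>0$ and $\Gamma\psi=t\psi$, put
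$$\mathsf P_\psi(Y,Z)=\frac{\Gamma(Y,Z)\psi(Z)}{t\psi(Y)},\qquad \mathsf P=\mathsf P_d .$$

An *extension* of $\mathcal C$ is a unitary tensor category $\mathcal T\supset\mathcal C$ whose objects are subobjects of objects of $\mathcal C$. Equivalently, it is a dominant unitary tensor functor. We write $\dim$, $\operatorname{Tr}$ and $\tau$ for the dimension, standard trace and normalized trace of $\mathcal T$. The Schur test gives $\dim V\ge\delta$.

A *grading* is a natural self-adjoint family $\xi_X\in\operatorname{End}_{\mathcal T}(X)$ with $\xi_{XY}=\xi_X\otimes1+1\otimes\xi_Y$. Gradings change sign under duality, so
$$\operatorname{Tr}\xi_V=0,\qquad \operatorname{Tr}e^{\xi_V}\ge\dim V,\ \text{ with equality only for }\xi=0.\tag{2.1}$$

Let $\bar R_W:\mathbb 1\to W\bar W$ be standard in $\mathcal C$, and put $\operatorname{tr}_W(f)=d(W)^{-1}\bar R_W^*(f\otimes1)\bar R_W$ on $\operatorname{End}_{\mathcal T}(W)$. In all our extensions these states are tracial. Their densities are then central and multiplicative. Hence there is a *modular grading* $\rho$ such that
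$$\operatorname{tr}_W=d(W)^{-1}\operatorname{Tr}(e^{\rho_W}\,\cdot\,),$$
and $(e^{-\rho_W/2}\otimes1)\bar R_W$ is standard in $\mathcal T$.

Constants $C_W$ depend only on $W$. Bending a $W$-strand changes norms by a factor of at most $C_W$. The Pimsner–Popa inequality gives $\|f\|\le C_W\|(\mathrm{id}\otimes\operatorname{tr}_W)f\|$ for $f\ge0$.

**Lemma 2.1.** *(i) If $Y\in I$, $0\ne y\subset Y$ in $\mathcal T$, and $f\in\operatorname{End}_{\mathcal C}(YW)$, then $f$ and its compression to $yW$ have the same normalized trace $\operatorname{tr}$.*

*(ii) Let $\mathcal C\subset\mathcal E\subset\mathcal T$. Let $y\subset X\in\mathcal E$ be an eigenspace of a grading of $\mathcal T$ that lies in no proper $\mathcal E$-subobject. Then $\|f\|\le C_W\|f|_{yW}\|$ for every $\mathcal E$-morphism $f$ defined on $XW$.*

*Proof.* Take the partial trace over $W$ of $f$ in (i), and of $f^*f$ in (ii). The first is a scalar. The second lies in $\operatorname{End}_{\mathcal E}(X)$, which acts faithfully on $y$. ∎

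### 2.2. The algebra of an extension

For an extension $\mathcal C\subset\mathcal E$, consider the ind-object
$$\mathcal B=\bigoplus_{W\in I}W\otimes\operatorname{Hom}_{\mathcal E}(W,\mathbb 1)$$
with its evaluation $\varepsilon:\mathcal B\to\mathbb 1$. Each $\mathcal E$-morphism $f:X\to Y$ equals $(\varepsilon\otimes1)\tilde f$ for a unique $\mathcal C$-morphism $\tilde f:X\to\mathcal BY$. The product $\mathrm m=\widetilde{\varepsilon\otimes\varepsilon}$ and the half-braiding $c_W=\widetilde{1_W\otimes\varepsilon}$ make $\mathcal B$ an algebra in the centre of ind-$\mathcal C$; see [BN, JP]. Its finite \*-subalgebras are connected Q-systems.

The extension has *finite index* if $\mathcal B$ is finite. It is *locally finite* if $\mathcal B$ is a union of finite \*-subalgebras.

Objects $N$ of the centre $Z(\mathcal E)$ carry half-braidings $c_W:WN\to NW$, not assumed unitary. A *derivation* with values in $N$ is a family of $\mathcal E$-morphisms $E_W:W\to NW$, natural for $\mathcal C$-morphisms, with
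$$E_{WW'}=E_W\otimes1+(c_W\otimes1)(1\otimes E_{W'}).$$
The *coefficients* of $E_W$ are the image of the bent morphism $W\bar W\to N$. The morphisms that commute with a derivation, or with a half-braiding, are closed under composition and tensor products.

**Lemma 2.2.** *Suppose $\mathcal E$ is generated by $\mathcal C$ and a grading $\xi$. Put $\mathcal B^+=\ker\varepsilon$. Then $\Omega=\mathcal B^+/(\mathcal B^+)^2$ belongs to $Z(\text{ind-}\mathcal E)$, is spanned by the coefficients of a derivation, and has no component of $\xi$-degree $0$.*

*Proof.* The half-braiding preserves $\mathcal B^+$ and its square. For $f:X\to Y$ in $\mathcal E$ we have
$$(\mathrm m\otimes1)(1\otimes c_Y)(\tilde f\otimes1)=(\mathrm m\otimes1)(1\otimes\tilde f)c_X,$$
since both sides lift $f\otimes\varepsilon$. Modulo $(\mathcal B^+)^2$, this says that the half-braiding of $\Omega$ is natural for $f$.

Let $\partial f$ be the image of $\tilde f$ under $\mathcal B=\mathbb 1\oplus\mathcal B^+\to\Omega$. The map $\partial$ vanishes on $\mathcal C$ and obeys the Leibniz rule for composition and tensor products. So $\partial\xi$ is a derivation whose coefficients span $\Omega$. The Leibniz rule also gives $(1\otimes p)\partial(p')p=0$ for spectral projections $p,p'$ of $\xi_W$, which is the last claim. ∎

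### 2.3. Categories of Lie type

Let $G$ be a compact connected Lie group with weight lattice $\Lambda$ and root lattice $Q$. In $G_q$ we allow one parameter $q\in(0,1]$ for each simple factor. The category $\operatorname{Rep}G_q$ is graded by $\Lambda/Q$.

**Definition 2.3.** A category *of Lie type* is one of the form
$$\bigoplus_{z\in\Lambda/Q}(\operatorname{Rep}G_q)_z\boxtimes\mathcal S_z ,$$
where $\mathcal S$ is a unitary tensor category, faithfully graded by $\Lambda/Q$, and $\mathcal S_0$ is a fusion category. The *classical dimension* of $V_\lambda\boxtimes s$ is $\dim_{\mathbb C}V_\lambda\cdot d(s)$.

If $\mathcal S_0$ is trivial, this category is the twist $(\operatorname{Rep}G_q)^\omega$ by a class $\omega\in H^3(\Lambda/Q,\mathbb T)$.

**Theorem 2.4.** *Every finitely generated unitary tensor category $\mathcal C$ with commutative fusion rules has a locally finite extension $\mathcal D$ of Lie type. The classical dimension of $X\in\mathcal C$ in $\mathcal D$ equals the norm of $X$ on $\ell^2(I)$, and it has polynomial growth.*

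For finite $I$ take $\mathcal D=\mathcal C$. Until Section 6 we assume that $I$ is infinite.

## 3. Highest weights

Suppose an extension is graded by a totally ordered abelian group. Write $W=\bigoplus W_\mu$, with projections $p_\mu$. Let $\lambda(X)$ be the largest weight of $X$, and put $X[\beta]=X_{\lambda(X)-\beta}$ and $X^+=X[0]$.

Let $\Pi_X$ be the projection onto the span of the $Z^+$, over all simple $\mathcal C$-subobjects $Z\subset X$. It is natural for $\mathcal C$-morphisms, and $\Pi_X\otimes\Pi_Y\le\Pi_{XY}$.

An object of $\mathcal C$ is *pure* if its simple summands all have the same highest weight. For pure $Y$, let $\hat p_\mu\in\operatorname{End}_{\mathcal C}(YW)$ project onto the summands of highest weight $\lambda(Y)+\mu$. For pure $X,Y$, the *Cartan product* $X\cdot Y\subset XY$ is the sum of the summands of highest weight $\lambda(X)+\lambda(Y)$. It is associative, commutative up to isomorphism, and $(X\cdot Y)^+=X^+Y^+$.

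**Theorem 3.1.** *There is an extension $\mathcal T$, faithfully graded by a lattice $\Lambda$ and generated by $\mathcal C$ and this grading, with the following properties.*

*(i) $\mathcal T_0$ is a fusion category, the modular grading $\rho$ lies in $\mathfrak a=\operatorname{Hom}(\Lambda,\mathbb R)$, and $\sum_{Y\in I,\,Y\subset V^n}(\dim Y)^2$ grows polynomially in $n$.*

*(ii) There are an archimedean order on $\Lambda$ and a pure object $U$ whose Cartan powers $Y_k=U^{\cdot k}$ satisfy*
$$\big\|(\hat p_\mu-1\otimes p_\mu)|_{Y_k[\beta]W}\big\|\to0\qquad\text{for all }W,\beta,\mu.\tag{3.1}$$
*For $k$ large in terms of $W$, every simple summand of $Y_kW$ of highest weight $\lambda(Y_k)$ occurs in $Y_k$.*

Our basic tool is a coupling. For $Y\in I$ and a simple $y\subset Y[\beta]$, put
$$\pi_y(\mu',\mu)=\operatorname{tr}_{yV}\big(\hat p_{\mu'}(1\otimes p_\mu)\big).$$
This is a probability measure supported on $\mu'\ge\mu-\beta$. By Lemma 2.1(i), its first marginal is the law of $\lambda(Z)-\lambda(Y)$ under $\mathsf P(Y,\cdot)$. Its second marginal is
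$$w(\mu)=e^{\rho(\mu)}\dim V_\mu/d(V).$$

Put $\epsilon(Y)=\|(1-\Pi_{YV})|_{Y^+V}\|$. By the Pimsner–Popa inequality, $\epsilon(Y)$ is small exactly when every $\pi_y$ with $y\subset Y^+$ is nearly concentrated on the diagonal.

### 3.1. Flat functions

A *limit* $M$ is a connected component at infinity of an ultrapower of the graph $I$. Its points are the simple objects of a $\mathcal C$-bimodule C\*-category inside the ultrapower of $\mathcal C$. Left and right multiplication have the same fusion matrices on $M$. Functions on $I$ with bounded increments induce functions on $M$, up to constants; we treat $\log d$ in this way. Limits of $M$, taken along arbitrary base points, are again limits.

For $f:M\to\mathbb R$, let $\hat f$ act on $m'\subset mW$ by $f(m')-f(m)$. Call $f$ *flat* if, on every $VmV$, the operator $\hat f$ of $(Vm)V$ equals $1_V\otimes\hat f$.

**Lemma 3.2.** *Let $\psi>0$ be an eigenfunction of $\Gamma$ on $M$. Put $f=\log(\psi/d)$ and $\Delta=\mathsf P_\psi f-f$. Then $\mathsf P_\psi\Delta\ge\Delta$, and equality everywhere implies that $f$ is flat. In particular, $f$ is flat if $\Delta$ is constant, and $f$ is always flat on some limit of $M$.*

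*Proof.* Fix $m$, and consider the isotypic projections for $m_1\subset Vm$, $m_2\subset mV$ and $m''\subset VmV$. The normalized trace of their product is a probability measure on triples. Under it, $m_1$ and $m_2$ are independent. By commutativity, both $(m_1,m'')$ and $(m_2,m'')$ are two-step paths of $\mathsf P$ from $m$.

Let $a,b,z$ be the values of $e^{f-f(m)}$ at $m_1,m_2,m''$. Then $\mathbb Ez=\mathbb E(ab)$, and
$$\frac{\mathbb E[z\log(z/ab)]}{\mathbb Ez}=(\mathsf P_\psi^2f-f)(m)-2(\mathsf P_\psi f-f)(m)=(\mathsf P_\psi\Delta-\Delta)(m).$$
The left side is a relative entropy. It is nonnegative, and it vanishes only if $z=ab$ almost surely, which is flatness at $m$.

Finally, $\Delta$ is bounded and subharmonic. So it is constant on a limit along points where it approaches its supremum. ∎

For flat $f$, the operator $\hat f$ is an endomorphism of the left module functor $m\mapsto mW$. Let $\mathcal T(M)$ be the extension generated by $\mathcal C$ and all these gradings, inside the category of left module endofunctors. Evaluation at any $m$ embeds $\operatorname{End}_{\mathcal T(M)}(W)$ in $\operatorname{End}(mW)$ and shows that $\operatorname{tr}_W$ is tracial.

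Thus the space $\mathfrak a(M)$ of flat functions modulo constants has dimension at most $d(V)^2$. It embeds in $\mathfrak a(M')$ for every limit $M'$ of $M$. The weights generate a lattice $\Lambda$ with $\operatorname{Hom}(\Lambda,\mathbb R)=\mathfrak a(M)$, and there is a map $\operatorname{wt}:M\to\Lambda$, defined up to translation. Call $M$ *stable* if $\mathfrak a(M')=\mathfrak a(M)$ for all its limits $M'$.

**Lemma 3.3.** *There is a stable limit $M$ with the following property. If $\rho$ is the modular grading of $\mathcal T(M)$ and $v(Y)$ is the largest eigenvalue of $\rho_Y$, then $v$ is flat on $M$ and defines the grading $\rho$.*

*Proof.* Put $\nu_s=(1-s)\sum_ks^k\mathsf P^k(\mathbb 1,\cdot)$. For $f$ with bounded increments,
$$\nu_s(\mathsf Pf-f)=s^{-1}(1-s)\big(\nu_s(f)-f(\mathbb 1)\big).\tag{3.2}$$
Let $s\to1$ along an ultrafilter, and put $\gamma=\lim(1-s)\nu_s(\log d)$.

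The $\nu_s$ escape to infinity. They converge to a probability measure on the compact space of ultrafilters on the pairs $(s,Y)$, each of which gives a pointed limit. The ratios of $\nu_s$ at neighbouring points are bounded. So a bounded nonnegative function whose mean tends to $0$ vanishes identically on almost every limit.

Off the unit, $\nu_s/d$ is an eigenfunction of $\Gamma$, and $\nu_s$ is asymptotically invariant under the associated kernel. By Lemma 3.2, $\theta=\log d-\frac12\log\nu_s$ is therefore flat on almost every limit. On such a limit,
$$\Gamma\sqrt{\nu_s}/\sqrt{\nu_s}=\operatorname{Tr}e^{\rho_V-\theta_V}\ge\dim V\ge\delta .$$
The mean of the left side is at most $\delta$. So, by (2.1), $\theta=\rho$ and $\dim V=\delta$ almost surely.

Since $\theta\ge\log d$ and $(1-s)\theta(\mathbb 1)\to0$, equation (3.2) shows that $\mathsf P\theta-\theta=\operatorname{tr}(\rho_V)$ has mean at least $\gamma$. Fix one of these extensions with $\dim V=\delta$ and $\operatorname{tr}(\rho_V)\ge\gamma$, and define $v$ in it.

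The function $v$ has bounded increments and $v\le\log d$. The coupling, applied to the real grading $\rho$, gives $\mathsf Pv-v\ge\operatorname{tr}(\rho_V)\ge\gamma$. By (3.2), the mean of $\mathsf Pv-v$ is asymptotically at most $\gamma$. Hence on some limit $M$ the increments of $v$ have, at every point, the law of $\rho_V$.

Then $de^{-v}$ is an eigenfunction with eigenvalue $\delta$ and constant $\Delta$. So $v$ is flat, and (2.1) identifies it with the modular grading of $\mathcal T(M)$. Its largest eigenvalue on $Y$ is $\max_{m'\subset mY}(v(m')-v(m))=v(Y)$. These properties pass to limits of $M$. Choose one with $\dim\mathfrak a$ maximal. ∎

**Lemma 3.4.** *If $M$ is stable, then $\operatorname{wt}$ has finite fibres.*

*Proof.* Let $\Gamma_\mu$ be the part of $\Gamma$ that shifts $\operatorname{wt}$ by $\mu$. Flatness and the equality of left and right fusion matrices show that the $\Gamma_\mu$ commute. They have no zero rows, and $\Gamma_\mu^T=\Gamma_{-\mu}$. The monomials of degree $0$ in the $\Gamma_\mu$ form a finitely generated monoid. Let $A$ be the sum of a symmetric generating set. The fibres are the connected components of $A$.

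An infinite fibre carries positive eigenfunctions of $A$ with arbitrarily large eigenvalue, obtained as limits of normalized Green functions. An extremal one, $\psi_0$, is an eigenfunction of every monomial $u$ of degree $0$, because $u$ is dominated by a power of $A$.

Extend the eigenvalues to a positive character $\chi$ on all monomials. For $u,u'$ of equal degree, the identity $u'u^Tu=uu^Tu'$ gives $u\psi_0/\chi(u)=u'\psi_0/\chi(u')$. These functions therefore glue to a positive joint eigenfunction $\psi$ of the $\Gamma_\mu$.

By Lemma 3.2 and stability, $\psi=de^{\xi\circ\operatorname{wt}}$ on some limit of $M$. But the $A$-eigenvalue of such a function does not depend on $\xi$. This contradicts the freedom in choosing the eigenvalue. ∎

### 3.2. Good limits

Fix $M$ as in Lemma 3.3, and put $\mathcal T=\mathcal T(M)$. Choose $\xi\in\mathfrak a$ injective on $\Lambda$, and order $\Lambda$ lexicographically by $(\rho,\xi)$. Thus $v=\rho\circ\lambda$.

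If $\epsilon$ vanishes on a limit, then the increments of $\lambda$ have law $w$ at each of its points. So $\lambda$ is flat there, by Lemma 3.2. Call such a limit *good* if $\lambda$ also has finite fibres on it.

**Lemma 3.5.** *Good limits exist.*

*Proof.* Let $Y,Z$ represent neighbouring points of $M$; asymptotics refer to the ultrafilter. For $y\subset Y^+$, the two marginals of $\pi_y$ have asymptotically the same $\rho$-mean.

Since $\mathsf P(Y,Z)\ge d(V)^{-2}$, there is a weight $\mu$ of $V$ with $0\le v(Z)-v(Y)-\rho(\mu)=o(1)$. The same holds with $Y$ and $Z$ exchanged. As $V$ has finitely many weights, adding the two relations shows that both errors are $0$. So $\pi_y$ is asymptotically concentrated on pairs with $\rho(\mu')=\rho(\mu)$, and on these $\xi(\mu')\ge\xi(\mu)$.

It follows that $u=\xi\circ\lambda$ has bounded increments on $M$. Put $\psi=de^{-v}$. Tilting the coupling by $e^{-\rho}$ and using $\operatorname{Tr}\xi_V=0$ gives $\mathsf P_\psi u\ge u$.

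The kernel $\mathsf P_\psi$ is reversible for $\psi^2$. Since $\Gamma_\mu\psi=(\dim V_\mu)\psi$, this measure gives all fibres of $\operatorname{wt}$ the same mass, which is finite by Lemma 3.4. Hence the mean of $\mathsf P_\psi u-u$ over large boxes of $\Lambda$ tends to $0$. So $\mathsf P_\psi u=u$ on some limit $M'$ of $M$.

On $M'$, the argument of the second paragraph applies to $\xi$. It shows that $\pi_y$ is asymptotically diagonal, so $\epsilon=0$. By stability, the functions $\eta\circ\lambda$, $\eta\in\mathfrak a$, exhaust $\mathfrak a(M')$. Now apply Lemma 3.4. ∎

### 3.3. Proof of Theorem 3.1

*Step 1: a cone.* Let $Z\subset X\cdot Y$ be simple. Then $Z^+V$ is within $\epsilon(Y)$ of $X^+\otimes\Pi(YV)\subset\Pi(XYV)$. Hence $\epsilon(Z)\le\epsilon(Y)$. If $\epsilon(Y)$ is small, Lemma 2.1(ii) also shows that every neighbour of $Z$ occurs in $X\cdot Y'$ for a neighbour $Y'$ of $Y$.

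Take a good limit. The values $\lambda(Y)$ span $\Lambda$, so choose $U_1,\dots,U_r\in I$ with $\lambda(U_i)$ a basis of $\Lambda\otimes\mathbb R$. By flatness, Cartan multiplication by $U_i$ maps each fibre of $\lambda$ onto another.

Pull a large portion of the limit back to $I$. This gives finite sets $F_\nu\subset I$ for $\nu$ in a large ball around some $\lambda_0$. On these sets $\epsilon$ is as small as we wish.

For $\lambda$ in the cone $K=\lambda_0+\sum\mathbb R_+\lambda(U_i)$, write $\lambda=\nu+\sum n_i\lambda(U_i)$ with $n_i\ge0$ and $\nu-\lambda_0$ bounded. Let $F_\lambda$ be the set of constituents of
$$U_1^{\cdot n_1}\cdots U_r^{\cdot n_r}\cdot F_\nu .$$
This is independent of the choices if the ball is large enough. By the first paragraph, $\epsilon$ is small on all $F_\lambda$. Away from $\partial K$, the neighbours of $F_\lambda$ lie in the sets $F_{\lambda+\mu}$, with $\mu$ a weight of $V$.

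Let $Y\in F_\lambda$. Bending the $V$-strand and using that $\epsilon$ is small at the neighbours of $Y$, we see that $\Pi_{YV}$ is close to $\Pi_Y\otimes1$. So the compression $\Pi(YV)\to Y^+V$ is invertible.

The compression $\Pi(YWV)\to Y^+WV$ is block triangular with respect to the highest weights in $YW$ and the weights of $W$. Its diagonal blocks are composites of the compressions for $W$ and for $V$. By induction and naturality,
$$Y^+W_\mu\cong\bigoplus_{Z\in F_{\lambda+\mu}}[YW:Z]\,Z^+\qquad\text{if }W\subset V^n\text{ and }\operatorname{dist}(\lambda,\partial K)\ge Cn.\tag{3.3}$$

*Step 2: growth.* Put $a(Y)=\dim Y^+$ and $\bar g(\lambda)=\sum_{Y\in F_\lambda}a(Y)g(Y)$. By (3.3) and Frobenius reciprocity, $\Xi=\bar a(\lambda)$ is constant away from $\partial K$. Likewise, $\Gamma g=tg$ implies
$$t\,\bar g(\lambda)=\sum_\mu\dim V_\mu\;\bar g(\lambda+\mu).$$

So $\overline{\dim}$ is a positive harmonic function for a symmetric finite range walk on $\Lambda$. By the Harnack inequality [LL, §6.3], it grows polynomially on each region $\operatorname{dist}(\lambda,\partial K)\ge c|\lambda|$. From now on, $\lambda\to\infty$ means within such a region.

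Choose $Y\in F_\lambda$ with $|\lambda|\le C'n$ and $\lambda$ deep enough for (3.3). For simple $X\subset V^n$ we get $\dim X\le\sum_Z[\bar YZ:X]\,a(Z)$. Therefore
$$\sum_X(\dim X)^2\le\dim Y\sum_Za(Z)\dim Z ,$$
where $Z$ runs over the $n$-ball around $Y$. This is polynomial in $n$.

By (3.3), any finite set of simple objects of $\mathcal T_0$ lies in $\overline{Y^+}\otimes\bigoplus_{Z\in F_\lambda}Z^+$ for a suitable $\lambda$. That object has dimension at most $\Xi^2$, so $\mathcal T_0$ is finite. This proves (i).

*Step 3: $\epsilon\to0$.* The function $h=\bar d\,e^{-\rho}$ lies between $1$ and a polynomial, and is harmonic for the walk with step law $w$. We claim that $h(\lambda+\mu)/h(\lambda)\to1$ for each weight $\mu$ of $V$.

Run the walk for $n\asymp|\lambda|$ steps. Condition on the steps that differ from $0$ and $\mu$. The number of steps equal to $\mu$ is then binomial. Outside an event of probability $e^{-c\sqrt n}$, shifting this number by one changes its weights by a factor $1+o(1)$. The claim follows.

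Now average the couplings $\pi_y$, $y\subset Y^+$, over $Y\in F_\lambda$ with weights proportional to $a(Y)d(Y)$. The marginals of the average are $w(\mu)h(\lambda+\mu)/h(\lambda)$ and $w(\mu)$. Since it is supported on $\mu'\ge\mu$, it is asymptotically diagonal.

Consequently, a limit based at points of maximal $d$ in $F_\lambda$ is good. Its fibres have $\sum a^2\le\Xi$, and $\sum a^2\le\Xi-1$ unless they exhaust the sets $F_\lambda$. Start Step 1 from a good limit whose value of $\sum a^2$ is within $1/2$ of the infimum over good limits. Then the second possibility is excluded, and $\epsilon\to0$ uniformly on $F_\lambda$.

*Step 4: bounded depth.* Replace the order by the one given by $\rho+s\xi$, with $s>0$ small and $\rho+s\xi$ injective on $\Lambda$. This does not change the highest weights of the $U_i$ or of the initial sets $F_\nu$. Hence it changes those of no $F_\lambda$.

We claim that, as $\lambda\to\infty$, every contraction $YV\to Z$ in $\mathcal C$ with $Y\in F_\lambda$ and $Z\in I$ has blocks $Y[\beta]V\to Z[\gamma]$ tending to $0$ for $\gamma\ne\beta$.

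The only depths that occur are $\gamma=\beta+\mu'-\mu$, with $\mu,\mu'$ weights of $V$. The order is archimedean, so we may assume inductively that the claim holds with $\beta$ replaced by any such $\gamma<\beta$. Bending the $V$-strand then shows that the blocks with $\gamma<\beta$ tend to $0$. Thus $\pi_y$, for $y\subset Y[\beta]$, is asymptotically supported on $\mu'\ge\mu$. Its marginals asymptotically agree, so it is asymptotically diagonal. This proves the claim.

Composing, we obtain the same statement for $V^n$ in place of $V$, and so (3.1) for objects of $F_\lambda$.

Finally let $U=\bigoplus F_{\lambda_1}$, where $\lambda_1=\lambda_0+n\sum\lambda(U_i)$ and $n$ is large. By (3.3), Cartan multiplication by $F_{\lambda_0}$ maps each deep $F_\lambda$ onto $F_{\lambda+\lambda_0}$. So the constituents of $U^{\cdot k}$ are exactly $F_{k\lambda_1}$, and (ii) follows. ∎

We record two consequences of (3.1) and Lemma 2.1(ii). First,
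$$\|\Pi_{Y_kW}-\Pi_{Y_k}\otimes1\|\to0.\tag{3.4}$$
Second, every $\mathcal T$-morphism $g:W\to W'$ is a polynomial in $\mathcal C$-morphisms and projections $p_\mu\otimes1$. So there are uniformly bounded $\mathcal C$-morphisms $\hat g_k:Y_kW\to Y_kW'$ with
$$\hat g_k-1\otimes g\to0\quad\text{on each }Y_k[\beta]W.\tag{3.5}$$

## 4. Roots

Keep the notation of Theorem 3.1, and fix $\xi\in\mathfrak a$ injective on $\Lambda$. In this section we construct the category $\mathcal D$.

### 4.1. Central objects

Let $\mathcal C\subset\mathcal E\subset\mathcal T$. For a central object $N$, let $c_i$ be the braiding in positions $i,i+1$ of $N^{\otimes n}$. The *quantum symmetrizer* is defined by
$$S_n=(S_{n-1}\otimes1)(1+c_{n-1}+\dots+c_{n-1}\cdots c_1).$$

**Lemma 4.1.** *Let $N\in Z(\text{ind-}\mathcal E)$ be spanned by the coefficients of a derivation $E$. Suppose that $N$ has no component of degree $0$ for some grading $\eta$ of $\mathcal E$. Then $N$ is finite, and $\dim S_n(N^{\otimes n})$ grows polynomially.*

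*Proof.* Let $N_k$ be spanned by the coefficients of $E_{V^k}$. The derivation rule gives $c_{V^l}(V^lN_k)\subset N_{k+l}V^l$. By naturality and Theorem 3.1(i), the coefficients of the $n$-th iterate of $E$ on $V^m$ have dimension at most $Cm^b$, with $C,b$ independent of $n$.

Expand this iterate on $W_1\cdots W_n$, and compress to the part where the $\eta$-degree of every $W_i$ changes. Only terms in which each $W_i$ is hit once survive. By naturality of $c$, their sum is $(S_n\otimes1)A$, where $A$ hits $W_1,\dots,W_n$ in this order.

The coefficient map of $A$ arises from the one for $W_2\cdots W_n$ by moving $\bar W_1$ across $N^{\otimes(n-1)}$ and applying the coefficient map of $E_{W_1}$. So its image contains $N_k^{\otimes n}$ when $W_i=V^{2^{i-1}k}$. Hence
$$\dim S_n(N_k^{\otimes n})\le C(2^nk)^b .$$
If $N=N_k$, we may instead take $W_i=V^k$, which gives the bound $C(nk)^b$.

Suppose $N$ is infinite. Then the $N_k$ increase strictly. Choose simple objects $X_i\subset N_i$ not contained in $N_{i-1}$. The map $S_n$ is injective on $\bigoplus_{i_1<\dots<i_n\le k}X_{i_1}\cdots X_{i_n}$. To see this, note that a strand moving to the right keeps its subobject; project the last factor modulo $N_{i-1}$, for the largest index $i$ present, and induct on $n$. So $\binom kn\le C(2^nk)^b$ for all $k$, which is false for $n>b$. ∎

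The next lemma plays the role of the Lie–Kolchin theorem.

**Lemma 4.2.** *Every nonzero $N\in Z(\mathcal E)$ has a nonzero quotient in $\mathcal T$ on which its half-braiding induces an object of $Z(\mathcal T)$. If the half-braiding is unitary, then $N$ itself belongs to $Z(\mathcal T)$.*

*Proof.* Let $J\subset N$ be spanned by the coefficients of all commutators $[p_\mu,c_W]$. The identity
$$[\xi,c_{W'W}]=[\xi,c_{W'}]c_W+c_{W'}[\xi,c_W]$$
shows that $J$ is invariant under $c$. On $N/J$ the half-braiding commutes with the grading, so it is natural for $\mathcal T$.

Let $X\subset Y_k$ be the $\mathcal E$-subobject generated by $Y_k^+$, and put $b_k=c_X|_{Y_k^+N}/\|c_X\|$. By Lemma 2.1(ii), $\|b_k\|$ is bounded below. The range of $b_k$ has bounded depth in $X$.

The morphism $c_{XW}=(c_X\otimes1)(1\otimes c_W)$ has norm $O(\|c_X\|)$. It commutes with the compression of $\hat p_\mu$ to $XW$. By (3.1),
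$$(b_k\otimes1)(1\otimes[p_\mu,c_W])\to0 .$$
Thus $b_k\to0$ on $Y_k^+J$, and $J\ne N$. In the unitary case $b_k$ is isometric, so $J=0$. ∎

For a family $g_x:Ax\to Bx$ natural in $x\in\mathcal T$, let $\langle g\rangle_\lambda$ be the average of $(\mathrm{id}\otimes\tau_x)g_x$ over the simple $x\in\mathcal T_\lambda$, with weights proportional to $(\dim x)^2$. Frobenius reciprocity gives the usual handle-slide identity, as in [NY2]:
$$\langle g_{W\,\cdot}\rangle_\lambda=\langle g\rangle_{\lambda+\mu}\otimes1_W\qquad(W\in\mathcal T_\mu).\tag{4.1}$$

**Lemma 4.3.** *Let $N\in Z(\mathcal T)$ be simple, and hence of a single weight.*

*(i) Up to isomorphism, $c_W=\kappa(\mu)u_W$ for $W\in\mathcal T_\mu$, where $\kappa$ is a positive character of $\Lambda$ and $u$ is a unitary half-braiding.*

*(ii) Let $b$ be a derivation with values in $N$, and suppose $N$ has weight $0$. If $N$ is the unit of $Z(\mathcal T)$, then $b\in\mathfrak a_{\mathbb C}$. Otherwise $b$ is inner: $b_W=\beta\otimes1-c_W(1\otimes\beta)$. An inner derivation with $c$ unitary and $(\mathrm{id}\otimes\tau)b_V=0$ vanishes.*

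*Proof.* (i) Put $\Psi_\lambda(T)=\langle c(1\otimes T)c^*\rangle_\lambda$ on $\operatorname{End}(N)$. By (4.1),
$$c_W(1\otimes\Psi_\lambda T)c_W^*=\Psi_{\lambda+\mu}T\otimes1 .$$
So the $\Psi_\lambda$ are commuting faithful positive maps. They have a common eigenvector $T\ge0$, with $\Psi_\lambda T=\kappa(\lambda)^2T$. Its range is invariant under $c$, so $T$ is invertible. Conjugate by $T^{1/2}$.

(ii) The derivation commutes with the grading, so it is natural for $\mathcal T$. With $\beta_\lambda=\langle b\rangle_\lambda$, equation (4.1) gives
$$b_W=\beta_{\lambda+\mu}\otimes1-c_W(1\otimes\beta_\lambda).$$
After subtracting an inner derivation, we may assume $\beta_0=0$, so that $b_W=\beta_\mu\otimes1$.

If $b\ne0$, the ranges of the $\beta_\lambda$ span a central subobject given by a representation of $\Lambda$. So $N$ is $\mathbb 1$ with a character, and $\beta$ is a $1$-cocycle of $\Lambda$. Such a cocycle is a coboundary unless the character is trivial. The last assertion is the equality case of the Cauchy–Schwarz inequality. ∎

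A *root* of weight $\alpha\ne0$ is a nonzero derivation $E$ with values in a simple $N\in Z(\mathcal T)$ of weight $-\alpha$. Bending $E^*$ gives a root $E^\dagger$ of weight $-\alpha$, with values in $\bar N$ and the same $\kappa$.

Put $e(\mu)=\operatorname{Tr}(E_V^*E_Vp_\mu)$. Taking norms in $E_{V\bar V}\bar R_V=0$ gives
$$e(\mu)=e^{\rho(\alpha)}\kappa(\mu+\alpha)^2\,e(-\mu-\alpha).$$
Applying this twice yields
$$\kappa(\alpha)=e^{-\rho(\alpha)}.\tag{4.2}$$
Call the root *classical* if $\rho(\alpha)=0$, and *deformed* otherwise.

If the double braiding of $N$ and $N'$ is trivial, the derivation rule shows that
$$[E,E']=(1\otimes E)E'-(c\otimes1)(1\otimes E')E$$
is again a derivation.

### 4.2. Classical roots

Let $\mathcal L$ be generated by $\mathcal C$ and $\rho$. It contains the standard solutions of $\mathcal T$. So the trace-preserving conditional expectation $\mathbb E:\mathcal T\to\mathcal L$ commutes with tensoring on both sides.

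In this subsection $\mathcal B$ is the algebra of $\mathcal L\subset\mathcal T$. The formula $\tilde f^*\tilde g=\mathbb E(f^*g)$ gives it a Hilbert structure for which its half-braiding is unitary. The family $D=\tilde\xi$ is a derivation with values in $\mathcal B$. It is natural for $\mathcal L$, and $(\mathrm{id}\otimes\tau)D_V=0$.

**Proposition 4.4.** *The coefficients of $D$ span a finite object $\mathfrak H$. It belongs to $Z(\mathcal T)$, and its braiding with itself is symmetric.*

*Proof.* Let $\mathfrak w\subset\mathcal B$ be the orthogonal complement of all finite invariant subobjects. Let $b$ be the $\mathfrak w$-component of $D$. We show that $b=0$. Since $\mathfrak w$ does not contain $\mathbb 1$, we have $(\mathrm{id}\otimes\tau_W)b_W=0$ for all $W$.

Put $T_W=(\mathrm{id}\otimes\tau_W)(b_Wb_W^*)$ and $\Psi(T)=(\mathrm{id}\otimes\tau_V)(c_V(1\otimes T)c_V^*)$. Then $T_{V^n}=\sum_{k<n}\Psi^kT_V$.

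The map $\Psi$ contracts the Hilbert–Schmidt norm. Its fixed points commute with $c$, so their spectral subspaces are finite invariant subobjects. Hence it has no nonzero fixed point, and the mean ergodic theorem gives $\|T_{V^n}\|=o(n)$.

Let $\mathsf Q$ be the walk $x\to Vx$ on the simple objects of $\mathcal L$. It is reversible for $\dim^2$. Put $\sigma(x)=b_x^*b_x\in\mathbb R_+$ and $s=\tau(b_V^*b_V)$. We have
$$b_{Vx}^*b_{Vx}=b_V^*b_V\otimes1+\sigma(x)+t_x+t_x^*,\qquad t_x=(b_V^*\otimes1)(c_V\otimes1)(1\otimes b_x).$$
Here $\tau(t_x)=0$ and $\tau(t_xt_x^*)=\tau(b_V^*c_V(1\otimes T_x)c_V^*b_V)$. Therefore $\mathsf Q\sigma-\sigma=s$. Moreover, the function
$$|\nabla\sigma|^2(x)=\sum_z\mathsf Q(x,z)|\sigma(z)-\sigma(x)|^2$$
has mean $O(1+\|T_{V^n}\|)=o(n)$ under $\mathsf Q^n(\mathbb 1,\cdot)$.

Put $p_n=\mathsf Q^n(\mathbb 1,\mathbb 1)$ and $f=\mathsf Q^{2n}(\mathbb 1,\cdot)/\dim^2$. Then $f\le p_{2n}$ and $\|f\|^2=p_{4n}$ in $\ell^2(\dim^2)$. The spectral theorem gives $\langle(1-\mathsf Q)f,f\rangle\le Cp_{2n}/n$. Summation by parts yields
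$$s\,p_{4n}=\langle f^2,\mathsf Q\sigma-\sigma\rangle\le C\langle(1-\mathsf Q)f,f\rangle^{1/2}\langle f^2,|\nabla\sigma|^2\rangle^{1/2}=o(p_{2n}).$$
By Theorem 3.1(i), $p_{2n}$ decays at most polynomially. So $s=0$ and $b=0$.

Thus $D_V$, and with it every $D_W$, takes values in one finite invariant subobject. Lemma 4.2 gives $\mathfrak H\in Z(\mathcal T)$.

The double braiding $m$ of $\mathfrak H\mathfrak H$ is an $\mathcal L$-morphism. Since $\varepsilon:\mathfrak H\to\mathbb 1$ is a central morphism, $(\varepsilon\otimes1)m=\varepsilon\otimes1$. Uniqueness of lifts gives $m=1$. ∎

Every classical root $E$ is a component of $D$. Indeed, $E$ is natural for $\mathcal L$. Applying this to the morphism $D_W$ gives
$$\big((1\otimes\varepsilon)E_{\mathcal B}\otimes1\big)D_W=(1\otimes\xi_W)E_W-E_W\xi_W=\xi(\alpha)E_W .$$

Naturality of $D$ for the morphism $D_W$ gives $[D,D]=(D_{\mathfrak H}\otimes1)D$. So all commutators of components of $D$ have partial trace zero on $V$. By Lemma 4.3(ii), the components of weight $0$ of $D$ and of these commutators are elements of $\mathfrak a_{\mathbb C}$.

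**Lemma 4.5.** *For a classical root, $N$ is invertible and has trivial self-braiding.*

*Proof.* Let $c$ be the self-braiding, so $c=c^*$ and $c^2=1$. Bending $[E,E^\dagger]$ gives, for some $\eta\in\mathfrak a$,
$$EE^*-(1\otimes E^*)(c\otimes1)(1\otimes E)=1_N\otimes\eta .$$
The partial trace of $c$ is a scalar $\theta$. Taking traces on $NV_\mu$ gives
$$e(\mu-\alpha)-\theta e(\mu)=\dim N\,\eta(\mu)\dim V_\mu .$$
Summing over $\mu$ shows $\theta=1$, and then $\eta\ne0$. Multiplying by $\eta(\mu)$ and summing shows $\eta(\alpha)>0$.

Choose $\mu$ with $e(\mu-\alpha)\ne0=e(\mu)$. Then $EE^*=\eta(\mu)>0$ on $NV_\mu$. For $A=E^*(1\otimes E^*)$ on $NNV_\mu$, the relation gives
$$0\le A^*A=\eta(\mu)\big(\eta(\mu-\alpha)+\eta(\mu)\,c\big).$$
Hence $-1$ is not an eigenvalue of $c$. So $c=1$ and $\dim N=\theta=1$. ∎

The objects $N$ of the classical roots therefore generate a symmetric category of graded Hilbert spaces inside $Z(\mathcal T)$. In it, braided commutators are ordinary commutators. The classical roots and $\mathfrak a_{\mathbb C}$ span a finite-dimensional Lie algebra, closed under adjoints and faithfully represented on $V$. It is reductive, with Cartan subalgebra $\mathfrak a_{\mathbb C}$. We fix Chevalley generators for it.

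### 4.3. Deformed roots

Let $E$ be a deformed root. By (4.2), the self-braiding of $N$ is $e^{\rho(\alpha)}\ne1$ times a unitary. Put $T_j=1+c_{n-1}+\dots+c_{n-1}\cdots c_j$ and $T_n=1$. The braid relations give the identity [DKKT]
$$T_j(1-c_{n-1}\cdots c_j)=(1-c_{n-1}^2c_{n-2}\cdots c_j)T_{j+1}.$$
So every $S_n$ is invertible. By Lemma 4.1, $(\dim N)^n$ grows polynomially, and $N$ is invertible.

All roots thus have scalar braidings. We use Rosso's lemma [Ro]; see also [AAH, §2]. It states that *if a diagonal braiding $(q_{ij})_{i,j\le2}$ has a Nichols algebra of polynomial growth, and $q_{11}$ is not a root of unity, then $q_{12}q_{21}=q_{11}^{-n}$ for an integer $n\ge0$.*

By Lemma 4.1 applied to $N\oplus N'$, this holds for a deformed root $E$ and any root $E'$ not proportional to it. So their double braiding $m(E,E')$ satisfies $|m|\le1$ if $\rho(\alpha)>0$ and $|m|\ge1$ if $\rho(\alpha)<0$. In both cases $|m|=1$ forces $m=1$. If $\upsilon$ is the double braiding of the unitary parts, then
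$$m(E,E')=\frac{\upsilon}{\kappa(\alpha')\kappa'(\alpha)},\qquad m(E,E'^\dagger)=\frac{\bar\upsilon\,\kappa(\alpha')}{\kappa'(\alpha)} .$$

Let $\rho(\alpha)>0$ and $\rho(\alpha')\ge0$. We claim that $m(E,E'^\dagger)=1$.

- If $E'$ is deformed, apply the lemma to $E$ and $E'^\dagger$ in both orders.
- If $E'$ is classical, then $\kappa'=1$. The two displayed numbers have product $1$, so both equal $1$.

Therefore
$$\upsilon=1,\qquad\kappa(\alpha')=\kappa'(\alpha).\tag{4.3}$$

Suppose $E'$ is not proportional to $E$. Then $|m(E,E')|\le1$ gives $\kappa(\alpha')\ge1$, so $\alpha'\ne\alpha$. Furthermore $[E,E'^\dagger]=0$. Otherwise it would be a root of weight $\alpha-\alpha'$ with character $\kappa\kappa'$, and its double braiding with $E$ would have modulus $\kappa(\alpha)^{-2}>1$.

Now take $E'=E$. By (4.3), the unitary self-braiding is $\theta=\pm1$. By Lemma 4.3(ii), $[E,E^\dagger]$ is a multiple $b(\kappa^2-1)$. With $q^2=\kappa(\alpha)<1$, taking traces gives
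$$e(\mu-\alpha)-\theta q^{-2}e(\mu)=b\,(\kappa(\mu)^2-1)\dim V_\mu .$$
If $b=0$, then $e=0$. If $\theta=-1$, the right side is nonnegative at both $\mu$ and $-\mu$, so it vanishes and again $e=0$. Hence $\theta=1$ and $b\ne0$.

After rescaling $E$, the operators $E$, $K=\kappa$ and $F=\pm E^*K^{-1}$ satisfy the relations of $U_q(\mathfrak{sl}_2)$. They act on the finite-dimensional spaces $\bigoplus_n\operatorname{Hom}(x,N^{\otimes n}W)$. The representation theory of $U_q(\mathfrak{sl}_2)$ shows that the sign is $+$. It also shows that $\kappa=q^{h}$ for an integral coroot $h$, and that the reflection $s_\alpha$ preserves the character of $V$.

**Proposition 4.6.** *There is a category $\mathcal D$ of Lie type, with weight lattice $\Lambda$, such that $\mathcal C\subset\mathcal D\subset\mathcal T$. Every root has weight in its root lattice $Q$. Its modular grading $\rho_{\mathcal D}$ in $\mathcal T$ agrees with $\rho$ on $Q$. Every $t\in\operatorname{Hom}_{\mathcal D}(\mathbb 1,W)$ satisfies $D_Wt=0$.*

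*Proof.* Let $E_1,\dots,E_l$ be the classical Chevalley generators together with the deformed roots with $\rho(\alpha)>0$, up to scalars. All the reflections preserve the inner product $\operatorname{Tr}(\eta_V\eta'_V)$ on $\mathfrak a$.

The deformed $\alpha_i$ are pairwise obtuse and lie in an open half-space, so they are linearly independent. By (4.3) they are orthogonal to the classical ones. Hence the $\alpha_i$ and their coroots form a based root datum on $\Lambda$, which defines $G$. Equation (4.3) also shows that the $q_i$ come from one parameter on each simple factor.

The unitary parts of the $N_i$ have trivial self-braidings and double braidings. They define a braided functor $\gamma\mapsto N^\gamma$ from $\operatorname{Hilb}_Q$ to $Z(\mathcal T)$. Let $\mathcal S$ be the de-equivariantization, with
$$\operatorname{Hom}_{\mathcal S}(X,Y)=\bigoplus_{\gamma\in Q}\operatorname{Hom}_{\mathcal T}(X,N^\gamma Y).$$
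It is graded by $\Lambda/Q$, with $\mathcal S_0\simeq\mathcal T_0$. The category $\mathcal T$ consists of the objects of $\mathcal S$ with a compatible $\Lambda$-grading.

In $\mathcal S$, the $E_i$ are endomorphisms of the objects of $\mathcal C$, natural for $\mathcal C$, with coproduct $E_i\otimes1+K_i\otimes E_i$. We have proved the Drinfeld–Jimbo relations other than the Serre relations, and those are automatic in finite-dimensional modules. This gives a unitary tensor functor from $\mathcal C$ to the category $\mathcal D$ of Definition 2.3.

The functor is dominant. With $V_\lambda\boxtimes s$, its image contains $V_\lambda\bar V_\lambda\boxtimes\mathbb 1$. Since all $E_i\ne0$, these objects generate $(\operatorname{Rep}G_q)_0$. And every $s$ occurs.

Equation (4.2) holds for $\mathcal D$ as well as for $\mathcal C$, so $\rho_{\mathcal D}(\alpha_i)=\rho(\alpha_i)$. Finally, the components of $D$ are gradings and classical roots, and these annihilate invariant vectors. ∎

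## 5. Local finiteness

It remains to show that $\mathcal C\subset\mathcal D$ is locally finite. We first show that it has no tangent vectors.

**Lemma 5.1.** *Let $x\in\mathcal T$ be simple, of nonzero weight. Suppose $\eta:\operatorname{Hom}_{\mathcal D}(\mathbb 1,W)\to\operatorname{Hom}_{\mathcal T}(x,W)$ is linear, natural in $W\in\mathcal C$, and satisfies*
$$\eta(t\otimes t')=\eta(t)\otimes t'+t\otimes\eta(t').$$
*Then $\eta=0$.*

*Proof.* Put $\zeta=\rho-\rho_{\mathcal D}$, and let $\mathcal E\subset\mathcal D$ be generated by $\mathcal C$ and $\zeta$. The object $\Omega$ of Lemma 2.2 is finite, by Lemma 4.1. If it were nonzero, Lemma 4.2 would produce a root with $\zeta(\alpha)\ne0$. This contradicts Proposition 4.6, so $\Omega=0$.

Restricted to $\mathcal E$, the adjoint of $\eta$ is a morphism $\mathcal B\to x$ that factors through $\Omega$. So $\eta$ vanishes on $\mathcal E$. By the Leibniz rule, $\eta$ is then natural for $\mathcal E$-morphisms. It now suffices to show that each $t\in\operatorname{Hom}_{\mathcal D}(\mathbb 1,W)$ lies in an $\mathcal E$-subobject of $W$ of weight $0$.

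Let $\mathbb E_{\mathcal C}$ be the $\operatorname{tr}$-preserving expectation onto $\mathcal C$, and put $s_n=\|(1-\mathbb E_{\mathcal C})\rho_{V^n}\|_2^2$. This expectation commutes with right tensoring and right partial traces. Hence
$$s_{n+1}-s_n=\|(1-\mathbb E_{\mathcal C})(1_{V^n}\otimes\rho_V)\|_2^2 ,$$
and the right side is non-increasing in $n$.

On a simple $Y$, the eigenvalues of $\rho_Y$ below $v(Y)-u$ have total trace at most $e^{-u}\dim Y$. So $s_n=O(\log^2n)$, and the increments tend to $0$. It follows that for every $g\in\operatorname{End}_{\mathcal L}(W)$, the $L^2$-distance from $1_{V^n}\otimes g$ to $\mathcal C$ tends to $0$.

The category $\mathcal E$ contains the standard solutions of $\mathcal D$. So the expectation $\mathbb E':\mathcal D\to\mathcal E$ commutes with left tensoring and preserves $\operatorname{tr}$. Approximating $1_{V^n}\otimes g$ by $\mathcal C$-morphisms, we get
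$$\operatorname{tr}(gf)=\operatorname{tr}(g\,\mathbb E'f)\qquad\text{for }f\in\operatorname{End}_{\mathcal D}(W).$$
Take $g=D_W^*D_W$ and $f=tt^*$. By Proposition 4.6 the left side is $0$. So $D_W$ vanishes on the support of $\mathbb E'(tt^*)$, and so does $\xi_W=(\varepsilon\otimes1)D_W$. This support is the required subobject. ∎

Let $t\in\operatorname{Hom}_{\mathcal D}(\mathbb 1,W)$ and let $k$ be large. By (3.4), there is a unique $\mathcal T$-morphism
$$\Phi_k(t)=1\otimes t+f_k(t):Y_k^+\to Y_kW$$
with range in $\Pi(Y_kW)$, where $f_k(t)$ takes values in $\bigoplus_{\beta>0}Y_k[\beta]W_\beta$. The same construction applies, naturally, to any object whose summands occur in $Y_k$.

Let $L_{k,j}:Y_k^+Y_j\to Y_{k+j}$ be the restriction of the Cartan projection. Uniqueness gives
$$f_{k+j}(t)=(L_{k,j}\otimes1)(1\otimes f_j(t)).\tag{5.1}$$

**Lemma 5.2.** *There is an invariant vector $s$ such that $e_k=\|f_k(s)\|$ has the following properties.*

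*(i) For every $t$ there are $j$ and $C$ with $\|f_{k+j}(t)\|\le Ce_k$ for all large $k$.*

*(ii) Either $e_k=0$ for large $k$, or $\limsup e_k^{1/k}>0$.*

*Proof.* Let $P$ be the projection onto the $\mathcal D$-subobject generated by the range of $\Pi$. It is natural for $\mathcal C$-morphisms. Put $X_k=PY_k$. By (3.4) and Lemma 2.1(ii),
$$\|(1-P)|_{X_kW}\|\to0.\tag{5.2}$$

For $W=U$, this gives $X_kU\cap Y_{k+1}\subset X_{k+1}$ for $k\ge k_0$. By induction,
$$X_{k_0}U^{j-k_0}\cap Y_j\subset X_j .$$
So the compression $A_j$ of $(1-P_{Y_{k_0}})\otimes1$ to $Y_j$ has range containing $Y_j\ominus X_j$.

Put $a_k=\|L_{k,k_0}(1\otimes(1-P))\|$. Associativity of the Cartan product gives $\|L_{k,j}(1\otimes A_j)\|\le a_k$. Therefore
$$\|L_{k,j}(1\otimes(1-P))\|\le C_ja_k.\tag{5.3}$$

Next we show that $(P\otimes1)f_j(t)=0$ for large $j$. This morphism equals $(P\otimes1)\Phi_j(t)-1\otimes t$. So its range lies in the weight $\lambda(Y_j)$ part of a $\mathcal D$-subobject of $X_jW$ with no higher weights. By (5.2) and (3.4), that part is within $o(1)$ of $Y_j^+W$. But the range is orthogonal to $Y_j^+W$, so it is $0$. Now (5.1) and (5.3) give $\|f_{k+j}(t)\|\le Ca_k$.

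Take $s=((1-P)\otimes1)\bar R:\mathbb 1\to Y_{k_0}\bar Y_{k_0}$. Apply the Cartan projection $Y_kY_{k_0}\to Y_{k+k_0}$ to $\Phi_k(s)$. The result has range in $\Pi(Y_{k+k_0}\bar Y_{k_0})$. It is within $e_k$ of $(L_{k,k_0}\otimes1)(1\otimes s)$, which has no component along $Y_{k+k_0}^+$. By (3.4), both morphisms have norm $O(e_k)$. After bending, $a_k\le Ce_k$. This proves (i).

For (ii), fix $\beta$. By (3.1), the Cartan projections $R_k:Y_k[\beta]U^+\to Y_{k+1}[\beta]$ are invertible for $k\ge k_1$, with $\|R_k^{\pm1}\|\le2$. Associativity gives
$$L_{1,k+1}(1\otimes R_k)=R_{k+1}(L_{1,k}\otimes1).$$
Put $B=R_{k_1}^{-1}L_{1,k_1}:U^+Y_{k_1}[\beta]\to Y_{k_1}[\beta]U^+$. On depth $\beta$, the map $L_{n,k_1}$ is then a product of $n$ maps $R_k$ with the iterate $(B\otimes1)\cdots(1\otimes B)$.

Let $g$ be the right partial trace of $ff^*$, where $f$ is the depth $\beta$ part of $f_{k_1}(s)$. Let $\Psi(T)=(\mathrm{id}\otimes\operatorname{Tr})(B(1\otimes T)B^*)$, a linear map on the finite-dimensional space $\operatorname{End}(Y_{k_1}[\beta])$. By (5.1), the squared norm of the depth $\beta$ part of $f_{k_1+n}(s)$ equals $\operatorname{Tr}\Psi^n(g)$, up to factors $C^{\pm n}$.

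A linear recurrent sequence that decays faster than every exponential is eventually zero. Only finitely many $\beta$ occur, so (ii) follows. ∎

*Proof of Theorem 2.4.* Suppose first that $\limsup e_k^{1/k}>0$. Choose $c>0$ with $e_kc^{-k}$ unbounded, and let $k$ run through the indices where this sequence reaches a new maximum. Then $e_{k-j}\le c^{-j}e_k$. By Lemma 5.2(i), $f_k(t)=O(e_k)$ for every $t$.

We check an approximate Leibniz rule. Let $Z=\hat p_0(Y_kW)$, which contains the range of $\Phi_k(t)$. Its summands occur in $Y_k$, so $\Phi_Z(t')$ is defined and $f_Z(t')=O(e_k)$.

The composite $\Phi_Z(t')\Phi_k(t)$ has range in $\Pi(Y_kWW')$. It equals
$$1\otimes t\otimes t'+f_k(t)\otimes t'+f_Z(t')\Phi_k(t).$$
By (3.5), $\Phi_k(t)$ is within $o(1)$ of the restriction of the $\mathcal C$-morphism $\hat p_0\hat t_k$. By naturality and (3.5) again, the last term is $(1\otimes t\otimes1)f_k(t')+o(e_k)$. In view of (3.4),
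$$f_k(t\otimes t')=f_k(t)\otimes t'+(1\otimes t\otimes1)f_k(t')+o(e_k).$$

Choose $\beta>0$ and simple objects $y\subset Y_k^+$ and $y'\subset Y_k[\beta]$ on which the compression of $f_k(s)$ has norm comparable to $e_k$. Bend $y'$. Simple objects of $\mathcal T$ have bounded dimension, so the norm stays comparable to $e_k$ on some simple $x\subset\bar y'y$. Along a subsequence, $\beta$ and the isomorphism class of $x$ are constant. An ultralimit of the compressed maps $f_k/e_k$ is then a nonzero $\eta$ as in Lemma 5.1, which is impossible.

So $e_k=0$ for large $k$. By Lemma 5.2(i), for each $t$ we have $f_k(t)=0$ for large $k$.

Take a finite set of invariant vectors closed under conjugation, and $k$ large for all of them. By Theorem 3.1(ii), each $t$ in the set has the following property: $Y_k^+\otimes t$ lies in the top weight part of a $\mathcal C$-subobject of $Y_kW$ whose summands all occur in $Y_k$.

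This property is preserved by sums, tensor products and $\mathcal C$-morphisms. If a nonzero $t$ has it and $W$ is simple, then $W\subset\bar Y_kY_k$. So our set generates a finite \*-subalgebra of $\mathcal B$, and the extension is locally finite.

Finally, the classical dimension in $\mathcal D$ is $\dim$. The Schur test gives $\|X\|\le\dim X$. By Theorem 3.1(i),
$$(\dim X)^{2n}=\sum_Y[(X\bar X)^n:Y]\dim Y\le\|X\|^{2n}\,n^{O(1)},$$
which gives the reverse inequality. ∎

## 6. Applications

### 6.1. Application to compact quantum groups

A unitary tensor category is *torsion-free* if every connected Q-system in it has the form $X\bar X$. For $\operatorname{Rep}\mathbb G$ this is Meyer's torsion-freeness of $\widehat{\mathbb G}$; see [ADC].

**Theorem 6.1.** *A finitely generated torsion-free unitary tensor category with commutative fusion rules is of Lie type. If $\mathbb G$ is a compact matrix quantum group with commutative fusion rules and torsion-free dual, then*
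$$\operatorname{Rep}\mathbb G\simeq(\operatorname{Rep}G_q)^\omega$$
*for a compact connected Lie group $G$, parameters $q$, and a class $\omega\in H^3(\Lambda/Q,\mathbb T)$.*

*Proof.* A finite \*-subalgebra of $\mathcal B$ has the form $X\bar X$. The character $\varepsilon$ makes $\mathbb 1$ a module over it in $\mathcal D$. So $\mathbb 1\cong Xx$ for some $x$, and $X\bar X=\mathbb 1$. Theorem 2.4 now gives $\mathcal B=\mathbb 1$, that is, $\mathcal C=\mathcal D$.

For $\mathcal C=\operatorname{Rep}\mathbb G$, the subcategory $\mathcal S_0$ corresponds to a finite quotient of $\mathbb G$. Its function algebra is a connected Q-system with a character, so it cannot be a nontrivial matrix algebra. Hence $\mathcal S_0$ is trivial. ∎

### 6.2. Application to hypergroups and multipliers

Voit's character $\chi_0$ of a discrete commutative hypergroup assigns to each point its norm in the regular representation [Vo]. Theorem 2.4 therefore gives the following.

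**Corollary 6.2.** *Let $\mathbb G$ be a compact matrix quantum group with commutative fusion rules. Voit's character of $\operatorname{Irr}(\mathbb G)$ is $\pi\mapsto\dim\pi/d(\pi)$, where $\dim$ is the classical dimension in $\mathcal D$. The deformed hypergroup has polynomial growth. If $\widehat{\mathbb G}$ is torsion-free, the deformed hypergroup is $\operatorname{Irr}(G)$.*

**Corollary 6.3.** *Let $\mathbb G$ be as in Theorem 6.1. If every simple factor of $G$ with $q\ne1$ has rank one, then $\widehat{\mathbb G}$ is weakly amenable with constant $1$ and has the Haagerup property, both through central multipliers. Otherwise $\mathbb G$ has an infinite quotient whose dual has central property (T).*

*Proof.* By [PV], these central properties depend only on $\operatorname{Rep}\mathbb G$.

In the first case, $\operatorname{Rep}\mathbb G$ is a full subcategory of a Deligne product of categories $\operatorname{Rep}SU_q(2)$ and an amenable category. Each factor has both approximation properties [DFY, PV], and these pass to products and full subcategories.

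In the second case, $\operatorname{Rep}\mathbb G$ contains the neutral component of $\operatorname{Rep}H_q$ for a simple $H$ of rank at least two, with $q\ne1$. This component has property (T) by [Ar, PV]. ∎

### 6.3. An extension of infinite index

If $\mathcal C$ has no infinite strictly increasing chain of connected Q-systems, the extension in Theorem 2.4 has finite index. A Fuss–Catalan category [BJ] shows that the index can be infinite. It is the free composite of the $A_3$ and $A_4$ subfactors considered by Bisch and Haagerup; see [Li].

**Example 6.4.** Form the free product of $\operatorname{Hilb}_{\mathbb Z/2}=\langle g\rangle$ and the Fibonacci category $\langle\phi\rangle$. Let $\mathcal C$ be the category of bimodules over $A=\mathbb 1\oplus g$. Its simple objects are $\mathbb 1$, an invertible object $\hat g$, and $Z_n=A\phi(g\phi)^{n-1}A$ for $n\ge1$. All are self-dual, so the fusion rules are commutative. With $Z_0=\mathbb 1\oplus\hat g$, we have
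$$Z_1Z_n=Z_{n-1}\oplus Z_n\oplus Z_{n+1}.$$
The assignment $Z_n\mapsto n+2$ is a dimension function of polynomial growth, so $\|Z_n\|=n+2$.

If $G$ were nonabelian, then in $\mathcal D$ the object $Z_1$ would have one of two forms. It would be $V_\lambda\boxtimes s$ with $\dim V_\lambda=3$, or $(V_\lambda\boxtimes s)\oplus s'$ with $\dim V_\lambda=2$, where $s$ and $s'$ are invertible. Then $Z_1Z_1$ would have exactly one, respectively two, invertible summands. The fusion rule requires at least two, respectively three.

So $G$ is a torus, and the simple objects of $\mathcal D$ have bounded dimension. Therefore
$$\dim\operatorname{Hom}_{\mathcal C}(Z_n,\mathcal BZ_n)=\dim\operatorname{End}_{\mathcal D}(Z_n)$$
is unbounded, and $\mathcal B$ is infinite.

This example contains a nontrivial fusion subcategory and has irrational dimensions. We do not know whether infinite index can occur for a quantum group of Kac type, or for a category with no nontrivial fusion subcategory.
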